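\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1in,right=1in,top=1.25in,bottom=1.25in]{geometry}
\usepackage{mathrsfs}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Ad}{Ad}
\def\BC{\mathbb C}
\def\BQ{\mathbb Q}
\def\BZ{\mathbb Z}
\def\cR{\mathcal R}
\def\cS{\mathscr S}
\def\cO{\mathcal O}
\def\cM{\mathcal M}
\def\cT{\mathcal T}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\ot{\otimes}

\begin{document}

\title{Torsion in skein modules and dimensions of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

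\begin{abstract}
The Kauffman bracket skein algebra of a surface is a flat deformation of its $SL_2$ character variety. The skein module of a 3-manifold can have torsion, and a problem of Przytycki asks whether this happens exactly when the manifold contains a closed essential surface.

We show that, with rational coefficients, the skein module of a closed 3-manifold has $(A\pm1)$-torsion if and only if its character variety is infinite. This proves Przytycki's conjecture at $A=\pm1$ for all closed non-Haken manifolds, and the same method proves it for all small knots. We also show that the skein module of every non-split two-component link with tunnel number one is torsion free over $\BZ[A^{\pm1}]$. Infinitely many of these links have an essential torus in their exterior, so essential surfaces do not always produce torsion. As an application we bound the dimension of the generic skein module from below by the length of the character scheme, with equality in the finitely generated case.
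\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Kauffman bracket skein module and its torsion}
Let $M$ be a compact oriented 3-manifold and $\cR=\BZ[A^{\pm1}]$. The Kauffman bracket skein module $\cS(M)$ is the $\cR$-module spanned by isotopy classes of framed links in $M$ subject to the relations
\[L_\times=AL_0+A^{-1}L_\infty,\qquad L\sqcup\bigcirc=(-A^2-A^{-2})L.\]
Over $\BC$, with $A=-1$, it becomes the coordinate ring $\BC[X(M)]$ of the $SL_2$ character scheme of $M$ \cite{Bu,PS1}.

When $M$ is a thickened surface, $\cS(M)$ is a free module and an algebra. If the surface is punctured, the algebra embeds into a quantum torus \cite{BW1}. It is an orderly finitely generated Noetherian domain \cite{AF,PS2}, and L\^e and Yu \cite{LY} extended these facts to stated skein algebras. For a general 3-manifold even the first property fails, since $\cS(M)$ may have torsion.

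In this paper an \emph{essential surface} is a closed two-sided surface, not parallel to the boundary, which is either incompressible or a sphere not bounding a ball. Przytycki's problem \cite[Problem 1.92(E)--(G)]{Ki}, see also \cite{Prz,BD}, has two halves.
\begin{itemize}
\item[(P1)] (Conjecture) If $M$ has no essential surface, then $\cS(M)$ is torsion free.
\item[(P2)] (Question) Does an essential surface, and in particular an essential torus, always produce torsion in $\cS(M)$?
\end{itemize}
The evidence for (P1) comes from explicit bases, for example for lens spaces \cite{HP}, two-bridge knots \cite{Le1} and two-bridge links \cite{LT}. Concerning (P2), Belletti and Detcherry \cite{BD} obtained torsion from large character varieties and answered the question positively for Seifert manifolds. Recent examples are in \cite{BLP,Ka}.

\subsection{Torsion at $A=\pm1$}
The torsion found through character varieties is $(A\pm1)$-torsion. For closed manifolds we determine exactly when it occurs.

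\begin{thm}[See Theorem \ref{thm.classical} and Corollary \ref{cor.iff}]\label{thm.1}
Let $\cS_\BQ(M)=\cS(M)\ot_\BZ\BQ$.
\begin{enumerate}
\item If $M$ is closed and connected, then $\cS_\BQ(M)$ has non-zero $(A\pm1)$-torsion if and only if $X(M)$ is infinite.
\item If $M$ is the exterior of a knot in $S^3$ and $\dim X(M)=1$, then $\cS_\BQ(M)$ has no $(A\pm1)$-torsion.
\end{enumerate}
\end{thm}

The new part of (1) is the absence of torsion. There is no assumption of finite generation, and the scheme $X(M)$ need not be reduced.

If $M$ has no essential surface, then $X(M)$ is finite in the closed case \cite{CS} and has dimension one in the knot case \cite{CCGLS}. Hence \emph{(P1) holds at $A=\pm1$, with rational coefficients, for all closed manifolds and all knot exteriors}. On the other hand there are closed Haken manifolds with finite character variety, both toroidal \cite{Mot} and hyperbolic \cite{BZ}. Their essential surfaces produce no $(A\pm1)$-torsion in $\cS_\BQ(M)$.

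\subsection{Essential tori without torsion}
Theorem \ref{thm.1} leaves open the possibility that an essential surface always produces torsion at some other prime of $\cR$. It does not.

\begin{thm}[See Theorem \ref{thm.tunnel} and Corollary \ref{cor.torus}]\label{thm.2}
Let $M$ be the exterior of a non-split two-component link with tunnel number one. Then $\cS(M)$ is torsion free over $\BZ[A^{\pm1}]$.

Consequently the answer to \textup{(P2)} is negative: there are infinitely many link exteriors which contain an essential torus and have torsion free skein module.
\end{thm}

The simplest example is the union of a trefoil and one of its meridians. For two-bridge links, which have tunnel number one, L\^e and Tran \cite{LT} showed that $\cS(M)$ is free by examining the leading terms of the relations. We replace leading terms by a rank argument at roots of unity, where the algebraic properties of the skein algebra of a punctured torus come into play.

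\subsection{Applications, related works}
For closed $M$ the \emph{generic dimension} $\dim_{\BQ(A)}\cS(M)\ot\BQ(A)$ is finite \cite{GJS}. Under a tameness hypothesis, Detcherry, Kalfagianni and Sikora \cite{DKS1} placed it between the number of points of $X(M)$ and $\dim_\BC\BC[X(M)]$. These bounds differ when $X(M)$ is not reduced.

\begin{thm}[See Corollary \ref{cor.dim}]\label{thm.3}
If $M$ is closed and $X(M)$ is finite, then the generic dimension of $\cS(M)$ is at least $\dim_\BC\BC[X(M)]$. Equality holds if $\cS_\BQ(M)$ is finitely generated over $\BQ[A^{\pm1}]$.
\end{thm}

By \cite{DKS2}, the equality applies to every closed irreducible non-Haken Seifert manifold.

Theorem \ref{thm.1} is proved by the usual criterion for flatness: every relation among the defining equations must lift. The lifts come from closed isotopies of links. The difficulty is to show that there are no further relations at a non-central abelian representation, where the equations are far from being a complete intersection. This is settled by a parity argument in local cohomology. The argument was suggested by the relation between skein modules and vanishing cycles \cite{GS} and by cohomological integrality \cite{BDIKP}, but it uses neither.

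We do not prove (P1) in full. Our results say nothing about torsion at primes other than $A\pm1$ for closed manifolds or knot exteriors.

\subsection{Organization of the paper}
Section \ref{sec.alg} contains the commutative algebra. Section \ref{sec.skein} recalls handle slides and the specializations of skein modules. Theorems \ref{thm.1} and \ref{thm.3} are proved in Section \ref{sec.classical}, and Theorem \ref{thm.2} in Section \ref{sec.tunnel}.

\section{Notations, algebraic preliminaries}\label{sec.alg}

We give two criteria for the absence of torsion and calculate the first homology of certain Koszul complexes.

\subsection{Notations, conventions}
For an $\cR$-algebra $k$ let $\cS(M;k)=\cS(M)\ot_\cR k$. We write $G=SL_2(\BC)$ and $\fg=\mathfrak{sl}_2(\BC)$, and $\Mat$ is the algebra of complex $2\times2$ matrices. The trace form identifies $\fg$ with its dual. The Chebyshev polynomials $T_N$ are defined by $T_N(x+x^{-1})=x^N+x^{-N}$.

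An \emph{odd field} is an algebraic closure $k$ of a finite field, together with a homomorphism $\cR\to k$ under which $-A$ has odd order.

\subsection{Criteria for torsion freeness}

\begin{lemma}\label{r.lift}
Let $D:C_1\to C_0$ be a map of modules over a domain, with $C_0$ free, and let $f$ be a non-zero scalar. Suppose every element of the kernel of $C_1/fC_1\to C_0/fC_0$ is the reduction of an element of $\ker D$. Then $\operatorname{coker}D$ has no $f$-torsion.
\end{lemma}

\begin{proof}
Suppose $fx=D(y)$. By assumption $y=y'+fy''$ with $D(y')=0$. Then $fx=fD(y'')$, and hence $x=D(y'')$.
\end{proof}

\begin{lemma}\label{r.odd}
Let $D$ be a map between free $\cR$-modules. If $D\ot k$ is injective for every odd field $k$, then $\operatorname{coker}D$ is torsion free.
\end{lemma}

\begin{proof}
Let $f\in\cR$ be irreducible. First we find an odd field in which $f=0$. Put $x=-A$. If $f$ is a prime number $p$ up to a unit, take $x=1$ in characteristic $p$. Otherwise we may assume that $f$ is a polynomial in $x$ of degree $e\ge1$ with $f(0)\ne0$.

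If $f$ is cyclotomic, take a root of $f$ in characteristic 2, where every non-zero element has odd order. If not, let $c$ be the leading coefficient of $f$ and $\alpha_1,\dots,\alpha_e$ its complex roots. By Kronecker's theorem, $|c|\prod_j\max(1,|\alpha_j|)>1$. Choose odd integers $n\to\infty$ such that $\alpha_j^{n-1}\to1$ whenever $|\alpha_j|=1$. As no $\alpha_j$ equals $1$, the resultant $\pm c^n\prod_j(\alpha_j^n-1)$ of $f$ and $x^n-1$ is unbounded. Hence it is divisible by some prime $p$, and $f$ has a root of odd order in characteristic $p$.

Any finite set of columns of $D$ has a maximal minor which is non-zero in this field, and therefore non-zero in the domain $\cR/(f)$. Thus $D$ is injective modulo $f$. By Lemma \ref{r.lift} there is no $f$-torsion. Since $\cR$ is a unique factorization domain, the lemma follows.
\end{proof}

\subsection{Koszul complex}
Let $F$ be a free module of finite rank over a commutative Noetherian ring $B$, and $\delta:F\to B$ a linear map with image $I$. The Koszul complex of $\delta$ has terms $K_j=\Lambda^jF$. Its first homology is
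\[H_1(\delta)=\ker\delta\,/\,\langle\delta(x)y-\delta(y)x\mid x,y\in F\rangle.\]
This module is annihilated by $I$, and it vanishes if $\delta$ is given by a regular sequence.

Suppose $F=F_1\oplus F_2\oplus F_3$ with free summands, where $\delta|_{F_1}$ is given by a regular sequence and $\delta(F_2)=0$. Let $\delta'$ be the reduction of $\delta|_{F_3}$ modulo the ideal $\delta(F_1)$. The Koszul complex is a tensor product of three factors, and so the projection onto $F_3$ induces an isomorphism
\begin{equation}\label{eq.elim}
H_1(\delta)/F_2\cong H_1(\delta').
\end{equation}

\subsection{Graded complete rings}\label{sec.graded}
For a finite dimensional representation $V$ of $\BC^*$, the ring $\BC[V]$ is $\BZ$-graded. Define
\[B(V)=\BC[V]\ot_{\BC[V]_0}\widehat{\BC[V]_0},\]
where the completion is at the origin. The degree zero part of $B=B(V)$ is a complete local ring $(B_0,\fm)$. Each $B_k$ is a finite $B_0$-module, and the graded Nakayama lemma holds for $B$. Homogeneous elements which vanish at the origin and have linearly independent differentials there form a regular sequence. The quotient by them is isomorphic to $B(V')$, where $V'$ is the common kernel of the differentials.

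We say that $B$ has \emph{type $(m,d)$} if $\BC[V]$ has $m$ variables of degree $1$, $m$ variables of degree $-1$, $d$ variables of degree $0$, and no others. In type $(m,0)$ with $m\ge1$, the ring $B_0$ is the completed cone over $\mathbb P^{m-1}\times\mathbb P^{m-1}$ and has dimension $2m-1$. The K\"unneth formula for line bundles gives the well-known fact (see also \cite{St})
\begin{equation}\label{eq.CM}
H^i_\fm(B_k)=0\quad\text{for } i<2m-1 \text{ and } |k|<m.
\end{equation}

\begin{proposition}\label{r.key}
Let $B$ have type $(m,d)$. Let $F$ be a graded free $B$-module with a basis consisting of $m$ elements of degree $1$ and $m$ elements of degree $-1$, and let $\delta:F\to B$ be a map of degree zero with image $I$. Assume that
\begin{enumerate}
\item $\dim B_0/I_0\le d$, and
\item there is $\sigma\in F_0$ with $\delta(\sigma)=0$ whose $2m$ coordinates have linearly independent differentials at the origin.
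\end{enumerate}
Then the degree zero part of $H_1(\delta)$ is generated by $\sigma$.
\end{proposition}

\begin{proof}
We may assume $m\ge1$. Since $\sigma$ is a cycle, $\sigma\wedge K$ is a subcomplex of the Koszul complex $K$. The quotient $\bar K$ has $H_1(\bar K)=H_1(\delta)/B\sigma$, and we must show that this vanishes in degree zero. Let $J$ be the ideal generated by the coordinates of $\sigma$. They form a regular sequence, so wedging with $\sigma$ gives an exact sequence
\begin{equation}\label{eq.wedge}
0\to K_0\to K_1\to\dots\to K_{2m}\to B/J\to0.
\end{equation}
In particular $\bar K_j$ embeds into $K_{j+1}$ for $j<2m$, while $\bar K_{2m}=B/J$ is a power series ring in $d$ variables.

Suppose $d>0$. By prime avoidance there is $t\in\fm$, with non-zero differential, such that $\dim B_0/(I_0,t)\le d-1$. This element is a non-zero-divisor on every $\bar K_j$, so $H_1(\bar K)/t$ embeds into $H_1(\bar K/t)$. The complex $\bar K/t$ is of the same kind over a ring of type $(m,d-1)$. By Nakayama's lemma and induction, it is enough to treat $d=0$.

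Let $C$ and $\bar C$ be the degree zero parts of $K$ and $\bar K$. For $y\in F_0$, wedging with $y$ is a null-homotopy of multiplication by $\delta(y)$ on $\bar C$. Hence the homology of $\bar C$ is annihilated by $I_0$ and has finite length. It therefore agrees with the local hypercohomology of $\bar C$. By the hypercohomology spectral sequence, it suffices to prove
\begin{equation}\label{eq.vanish}
H^{j-1}_\fm(\bar C_j)=0\quad\text{for }1\le j\le2m.
\end{equation}
The module $C_j$ is a direct sum of modules $B_k$ with $|k|\le\min(j,2m-j)$. By \eqref{eq.CM} it has depth $2m-1$ whenever $j\ne m$.

For $j<m$, the degree zero part of \eqref{eq.wedge} gives a resolution
\[0\to C_0\to\dots\to C_j\to\bar C_j\to0.\]
Thus $\bar C_j$ has depth at least $2m-1-j\ge j$, which proves \eqref{eq.vanish}.

For $m\le j<2m$, we use the other half of \eqref{eq.wedge},
\[0\to\bar C_j\to C_{j+1}\to\dots\to C_{2m}\to\BC\to0.\]
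All the middle terms have depth $2m-1$, and $j-1<2m-1$. Dimension shifting gives
\[H^{j-1}_\fm(\bar C_j)\cong H^{2j-2m-1}_\fm(\BC).\]
This is zero, because $2j-2m-1$ is odd and $\BC$ has local cohomology only in degree zero. Finally $\bar C_{2m}=\BC$, so \eqref{eq.vanish} holds for $j=2m$ as well.
\end{proof}

\section{Skein modules}\label{sec.skein}

\subsection{Handle slides}\label{sec.slide}
Let $H$ be a handlebody of genus $g$. It is a thickened surface, so $\cS(H)$ is free, with a basis of multicurves \cite{Prz}.

Let $\gamma\subset\partial H$ be a simple closed curve, cut by two points $p,p'$ into arcs $\alpha,\alpha'$. Frame $\gamma$ by a vector field tangent to $\partial H$. Let $\cS(H;\gamma)$ be the skein module of framed tangles in $H$ whose endpoints are $p,p'$ and whose framing at these points is that of $\gamma$. Closing a tangle with $\alpha$ or $\alpha'$ gives two maps
\[\cl_\alpha,\cl_{\alpha'}:\cS(H;\gamma)\to\cS(H).\]
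Replacing $\alpha$ by $\alpha'$ in a link is called a \emph{slide} along $\gamma$.

Suppose $M$ is obtained from $H$ by attaching 2-handles along $\gamma_1,\dots,\gamma_r$ and then some 3-handles. The handle sliding lemma \cite{HP,Prz} says that $\cS(M)$ is the cokernel of
\begin{equation}\label{eq.D}
D:\bigoplus_{i=1}^r\cS(H;\gamma_i)\to\cS(H),\qquad D=\sum_i\bigl(\cl_{\alpha_i'}-\cl_{\alpha_i}\bigr).
\end{equation}
A slide along any curve in $\partial H$ parallel to $\gamma_i$ changes a link by an element $D(y)$, where $y$ is a tangle in the $i$-th summand.

\subsection{Classical limit}\label{sec.limit}
Let $\cO=\BC[G^g]$ be the ring of functions on $\Hom(\pi_1H,G)$. Each word in $\pi_1H$ defines an element of $\Mat\ot\cO$. Over $\BC$ with $A=-1$, sending a knot to minus the trace of its holonomy gives an isomorphism $\cS(H;\BC)\cong\cO^G$ \cite{Bu,PS1}.

Let $\alpha$ be short, and use it as the base point. Sending in addition the arc of a tangle to its holonomy gives an isomorphism
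\begin{equation}\label{eq.cov}
\cS(H;\gamma)\ot_\cR\BC\cong(\Mat\ot\cO)^G.
\end{equation}
Indeed, the map is onto by the first fundamental theorem of invariant theory \cite{Pro}. For injectivity, attach a 1-handle to $H$ joining $p$ and $p'$, and close all tangles through it. This takes the basis of simple diagrams injectively into the basis of the skein module of the new handlebody, where the previous isomorphism applies.

Let $w_i\in\pi_1H$ be the word of $\gamma_i$. Define a $G$-equivariant $\cO$-linear map
\begin{equation}\label{eq.delta}
\delta:\cM=\bigoplus_{i=1}^r(\Mat\ot\cO)\,e_i\to\cO,\qquad\delta(ue_i)=\tr\bigl(u(w_i-1)\bigr).
\end{equation}
Its image $I$ is the ideal of the scheme $\Hom(\pi_1M,G)$. Under \eqref{eq.cov}, the specialization of $D$ at $A=-1$ is the restriction of $-\delta$ to $\cM^G$.

\subsection{Roots of unity}\label{sec.roots}
Let $P$ be a torus with one hole, and write $\cS(P;k)$ for the skein algebra of $P\times[-1,1]$. Let $k$ be an odd field in which $-A$ has order $N$. We write $\cS_{-1}(P;k)$ for the skein algebra over the same field with $A$ replaced by $-1$. We will use three facts.
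\begin{enumerate}
\item[(F1)] Threading every component of a link by $T_N$ defines an injective algebra homomorphism $\Phi:\cS_{-1}(P;k)\to\cS(P;k)$ with central image $Z$ \cite{BW2}.
\item[(F2)] A knot threaded by $T_N$ is transparent: passing another strand through it does not change the skein \cite{BW2,Le2}.
\item[(F3)] The algebra $\cS(P;k)$ is a domain, and it is spanned by the ordered monomials in finitely many simple closed curves \cite[Theorem 2]{LY}.
\end{enumerate}
In the references, (F1) and (F2) are stated over $\BC$. They are identities in the free skein modules of thickened surfaces, so they hold over $\BZ[\zeta]$, where $\zeta$ is a primitive $N$-th root of unity, and then over $k$. Injectivity of $\Phi$ holds over $k$ because the leading term of a threaded multicurve is its $N$-fold parallel. Since $T_N$ is monic, (F1) and (F3) show that $\cS(P;k)$ is a finitely generated torsion free module over the domain $Z$.

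\section{Torsion at $A=\pm1$}\label{sec.classical}

Throughout this section $M$ is either a closed connected manifold or the exterior of a knot in $S^3$. Put $d=0$ in the first case and $d=1$ in the second. Choose a handle decomposition with a handlebody $H$ of genus $g$ and $r=g-d$ handles of index 2. There is one 3-handle if $M$ is closed, and none otherwise.

\subsection{Absence of torsion and generic dimension}

\begin{theorem}\label{thm.classical}
If $\dim X(M)\le d$, then $\cS_\BQ(M)$ has no $(A\pm1)$-torsion.
\end{theorem}

\begin{corollary}\label{cor.dim}
Suppose $M$ is closed and $X(M)$ is finite. Then the generic dimension of $\cS(M)$ is at least $\dim_\BC\BC[X(M)]$. Equality holds if $\cS_\BQ(M)$ is a direct sum of cyclic $\BQ[A^{\pm1}]$-modules, and in particular if it is finitely generated.
\end{corollary}

\begin{corollary}\label{cor.iff}
For closed $M$, the module $\cS_\BQ(M)$ has non-zero $(A\pm1)$-torsion if and only if $X(M)$ is infinite.
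\end{corollary}

\begin{proof}[Proof of the corollaries]
A spin structure gives a semilinear automorphism of $\cS(M)$ covering $A\mapsto-A$ \cite{Ba}, so the two signs behave in the same way.

Suppose there is no $(A+1)$-torsion. Then a linear relation in $\cS_\BQ(M)$ can be divided by $A+1$ until it is non-trivial at $A=-1$. Hence elements which are independent at $A=-1$ are independent over $\BQ(A)$, and the generic dimension is at least $\dim_\BC\BC[X(M)]$. As the generic dimension is finite \cite{GJS}, the scheme $X(M)$ is finite. Together with Theorem \ref{thm.classical}, this proves the inequality and Corollary \ref{cor.iff}.

If $\cS_\BQ(M)$ is also a direct sum of cyclic modules, its localization at the prime $(A+1)$ is free. This gives the equality.
\end{proof}

In the rest of the section we prove Theorem \ref{thm.classical}. By Lemma \ref{r.lift}, applied over $\BC[A^{\pm1}]$, we have to lift every element of $(\ker\delta)^G$ to $\ker D$. We construct some elements which lift in Subsection \ref{sec.iso}, and then show that they span.

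\subsection{Relations from closed isotopies}\label{sec.iso}
Suppose a sequence of slides and inverse slides takes a framed link in $H$ back to itself. The tangles describing these slides, taken with signs, add up to an element of $\ker D$.

Assume $M$ is closed, and let $\Sigma$ be the boundary of the 3-handle. It consists of a planar part of $\partial H$ and $2r$ disks, two on each 2-handle. Take a link which meets $\Sigma$ in an arc avoiding the disks. Rotate the arc once around $\Sigma$, keeping its endpoints fixed, so that it crosses the disks one at a time. The two strands leaving the endpoints acquire opposite twists, so we return to the same framed link. Each crossing of a disk is a slide or an inverse slide. If the rest of the link represents $u$ under \eqref{eq.cov}, the resulting element of $\ker D$ reduces to
\[\sigma(u)=\sum_{k=1}^{2r}\varepsilon_k\,b_kua_k\,e_{i_k},\]
where the signs $\varepsilon_k$ and the words $a_k,b_k$ do not depend on the link. This formula defines an equivariant map $\sigma:\Mat\ot\cO\to\cM$. It takes values in $\ker\delta$, since the sum defining $\delta(\sigma(u))$ telescopes.

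Assume $M$ is a knot exterior, and let $\Sigma=\partial M$. This torus also consists of a planar part of $\partial H$ and $2r$ disks. Push a meridian $\mu\subset\Sigma$, with the surface framing, once around $\Sigma$. We get an element of $\ker D$, whose reduction we call $\sigma\in(\ker\delta)^G$. If a fixed link in the interior of $H$ is added, representing $f\in\cO^G$, the reduction is $f\sigma$.

At a representation of $\pi_1M$ the value of $\sigma(u)$ is $\sum_k\varepsilon_ka_k^{-1}ua_ke_{i_k}$. This is the cellular 2-chain, with twisted coefficients, given by the surface $\Sigma$ and the flat section $u$. In the knot case, the value of $\sigma$ is the 2-chain given by $\Sigma$ and the flat section $\mu$.

Let $\cT\subset\ker\delta$ be the $\cO$-submodule generated by
\begin{enumerate}
\item[(T1)] the elements $\delta(x)y-\delta(y)x$ for $x,y\in\cM$,
\item[(T2)] the elements $(1+w_i^{-1})e_i$, which lie in $\ker\delta$ since $\tr w_i=\tr w_i^{-1}$,
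\item[(T3)] the elements $\sigma(u)$ in the closed case, or the element $\sigma$ in the knot case.
\end{enumerate}

\begin{lemma}\label{r.T}
Every element of $\cT^G$ is the reduction of an element of $\ker D$.
\end{lemma}

\begin{proof}
Each of (T1)--(T3) is the image of an equivariant map from a free $\cO$-module. Since $G$ is reductive, it is enough to lift the images of the invariants of these three modules. For (T3) this was just done.

For (T2), the invariants are the elements $f\in\cO^G$. Take a link representing $f$ and add a small unknot next to $\gamma_i$. One slide turns the unknot into $\gamma_i$. A second slide, in the opposite direction, turns this curve back into the unknot. Up to sign, the reduction is $f(1+w_i^{-1})e_i$.

For (T1), identify $u\in\Mat\ot\cO$ with the linear function $Y\mapsto\tr(uY)$ of an extra matrix variable. The invariants coming from the $i$-th and $j$-th summands of $\cM$ are then the invariant functions $\phi(Y,Y')$ which are bilinear in two extra matrices. By the first fundamental theorem they are spanned by products of traces of words in which $Y$ and $Y'$ occur once each. Up to sign, such a product is represented by a link with two marked arcs, lying on disjoint curves parallel to $\gamma_i$ and $\gamma_j$. Slide the first arc, slide the second, undo the first slide, and undo the second. The reduction of this closed sequence is
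\[\bigl(\phi(Y,1)-\phi(Y,w_j)\bigr)e_i+\bigl(\phi(w_i,Y')-\phi(1,Y')\bigr)e_j,\]
which is the image of $\phi$ under (T1).
\end{proof}

\subsection{Localization}\label{sec.loc}
Let $\mathcal N=\ker\delta/\cT$. By Lemma \ref{r.T}, it remains to prove $\mathcal N^G=0$. The module $\mathcal N$ is annihilated by $I$, so $\mathcal N^G$ is a finite module over $\BC[X(M)]$. We will show that it vanishes at each $\chi\in X(M)$. Let $\rho$ be a representation with character $\chi$ and closed orbit. It is irreducible, central, or diagonal and non-central.

We work on the invariant open set where $\tr w_i\ne-2$ for all $i$. There the elements (T2) span a complement of
\[F=\bigoplus_{i=1}^r(\fg\ot\cO)\,e_i\subset\cM.\]
Let $\sigma_1,\dots,\sigma_n\in F$ be the projections along this complement of the following elements. In the closed case $n=3$, and we take $\sigma(u)$ for $u$ in a basis of $\fg$. In the knot case $n=1$, and we take $\sigma$. Then
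\begin{equation}\label{eq.N}
\mathcal N\text{ is a quotient of }H_1(\delta|_F)/\langle\sigma_1,\dots,\sigma_n\rangle.
\end{equation}

Let $\rho'$ be any representation of $\pi_1M$, and let $C_*(\rho')$ be the cellular chain complex of the handle decomposition with coefficients in $\Ad\rho'$. The fiber of $F$ at $\rho'$ is $C_2(\rho')$, and the cotangent space of $G^g$ is $C_1(\rho')$. By Fox calculus, the boundary map $\partial_2$ sends $y$ to the differential of $\delta(y)$ at $\rho'$. In the closed case the values of the $\sigma_j$ describe $\partial_3$.

\begin{lemma}\label{r.indep}
If $\rho'$ has finite centralizer, then $\sigma_1,\dots,\sigma_n$ are linearly independent at $\rho'$.
\end{lemma}

\begin{proof}
Poincar\'e duality gives $H_3(M,\partial M;\Ad\rho')\cong H^0(M;\Ad\rho')=0$. In the closed case this says that $\partial_3$ is injective.

In the knot case it says that $H_2(\partial M;\Ad\rho')\to H_2(M;\Ad\rho')$ is injective. The meridian normally generates $\pi_1M$, so $\rho'(\mu)$ is not central. Its traceless part is a non-zero flat section on $\partial M$ and defines a non-zero class in $H_2(\partial M;\Ad\rho')$. The image of this class is represented by the value of $\sigma_1$.
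\end{proof}

\subsection{Irreducible and central representations}
In these two cases we show that $\mathcal N$ vanishes at $\rho$. The support of $\mathcal N$ is closed and invariant, so it then misses every representation with character $\chi$.

Suppose $\rho$ is irreducible. By Lemma \ref{r.indep}, the $\sigma_j$ are part of a basis of $F$ near $\rho$. The remaining basis vectors give $3r-n=3g-3-d$ equations generating $I$. Their zero set has dimension at most $3+d$ at $\rho$, because $\dim X(M)\le d$ and irreducible representations with the same character are conjugate. Thus they form a regular sequence. By \eqref{eq.elim} and \eqref{eq.N}, the module $\mathcal N$ vanishes at $\rho$.

Suppose $\rho$ is central. The hypothesis on $X(M)$ implies that a closed $M$ is a rational homology sphere. In both cases we therefore have
\begin{equation}\label{eq.betti}
\dim H_1(M;\BC)=d,\qquad H_2(M;\BC)=0.
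\end{equation}
The local system $\Ad\rho$ is trivial, so $\partial_3=0$ and $\partial_2$ is injective. Hence the $3r$ equations have independent differentials, and $H_1(\delta|_F)$ vanishes at $\rho$.

\subsection{Non-central abelian representations}
Suppose $\rho$ is diagonal and not central. Its centralizer is the diagonal torus $T$. We grade representations of $T/\{\pm1\}\cong\BC^*$ so that
\[\Ad\rho=\BC_\psi\oplus\BC\oplus\BC_{\psi^{-1}}\]
has degrees $1,0,-1$. Here $\psi$ is a non-trivial character of $\pi_1M$. In the knot case $\psi(\mu)\ne1$, so $\partial M$ is acyclic for $\psi^{\pm1}$. The Euler characteristic and Poincar\'e duality now show that the four spaces $H_1(M;\BC_{\psi^{\pm1}})$ and $H_2(M;\BC_{\psi^{\pm1}})$ have a common dimension $m$.

Let $V$ be the normal space of the orbit at $\rho$, so that $V^*=\ker\partial_1\subset C_1(\rho)$. By Luna's slice theorem \cite{Lu}, restriction to a slice is an exact functor from finite equivariant $\cO$-modules to graded $B(V)$-modules. The degree zero part of the restriction of a module is the completion at $\chi$ of its invariants. From now on we regard $F$ and $\delta$ as defined over $B(V)$.

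Choose a graded decomposition $F=F_1\oplus F_2\oplus F_3$ as follows.
\begin{itemize}
\item The fiber of $F_1$ at the origin is a complement of $\ker\partial_2$ in $C_2(\rho)$.
\item In the knot case $F_2=0$. In the closed case we take $\sigma_1,\sigma_2,\sigma_3$ of degrees $0,1,-1$ and let $F_2$ be spanned by $\sigma_2,\sigma_3$. Its fiber is $\operatorname{im}\partial_3$, since $\ker\partial_3$ is the line of degree zero.
\item The fiber of $F_3$ consists of cycles and maps isomorphically onto $H_2(M;\Ad\rho)$.
\end{itemize}
The equations from $F_1$ have independent differentials. The quotient by them is $B=B(V')$, where $V'$ is dual to $H_1(M;\Ad\rho)$. By \eqref{eq.betti}, the ring $B$ has type $(m,d)$, and $F_3$ has $m$ basis vectors in each of the degrees $\pm1$ and no others.

Let $\delta'$ be the induced map on $F_3\ot B$, and let $\sigma'$ be the image of $\sigma_1$ in this module. By \eqref{eq.elim} and \eqref{eq.N}, it suffices to show that $\sigma'$ generates the degree zero part of $H_1(\delta')$. We check the hypotheses of Proposition \ref{r.key}. The first holds because $B_0/I_0$ is the completed local ring of $X(M)$ at $\chi$.

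For the second, let $V'_+\subset V'$ be the $m$-dimensional subspace on which the coordinates of degrees $0$ and $-1$ vanish. On $V'_+$, a function of degree $-1$ vanishes and a function of degree $1$ is linear. The equations from $F_3$ have zero differential at the origin, so they all vanish on $V'_+$. Thus a non-zero point of $V'_+$ is a representation $\rho'$ of $\pi_1M$. Its stabilizer in $T$ is finite, and by the slice theorem this is its whole centralizer.

We claim that $\sigma'$ does not vanish at $\rho'$. If it did, then a linear combination of the $\sigma_j$, with $\sigma_1$ having coefficient $1$, would take a value in the fiber of $F_1$ at $\rho'$. By Lemma \ref{r.indep} this value is non-zero, and it is a cycle in $C_2(\rho')$. But $\partial_2$ is injective on the fiber of $F_1$ at $\rho'$, since the equations from $F_1$ are part of a coordinate system on the slice. This proves the claim.

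Consequently the $m$ coordinates of $\sigma'$ of degree $1$ restrict to linear functions on $V'_+$ with no common zero except the origin. Their differentials are therefore independent. The same argument applies to the $m$ coordinates of degree $-1$, and the second hypothesis holds.

Proposition \ref{r.key} shows that $\mathcal N^G$ vanishes at $\chi$. Hence $\mathcal N^G=0$. By Lemmas \ref{r.T} and \ref{r.lift} there is no $(A+1)$-torsion over $\BC[A^{\pm1}]$, and so there is none over $\BQ[A^{\pm1}]$. The case of $A-1$ follows from \cite{Ba}. This completes the proof of Theorem \ref{thm.classical}.\qed

\section{Links with tunnel number one}\label{sec.tunnel}

Throughout this section $H$ has genus two, and $M$ is obtained from $H$ by attaching a 2-handle along a separating curve $\gamma\subset\partial H$. The ground ring is $\cR=\BZ[A^{\pm1}]$.

\subsection{Absence of torsion}

\begin{theorem}\label{thm.tunnel}
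If $\gamma$ is not null-homotopic in $H$, then $\cS(M)$ is a torsion free $\cR$-module.
\end{theorem}

The exterior of a two-component link with tunnel number one is of this form. If $\gamma$ is null-homotopic, then $\pi_1M$ is free of rank two and the link is split. Thus Theorem \ref{thm.tunnel} gives the first statement of Theorem \ref{thm.2}.

\begin{corollary}\label{cor.torus}
Let $K$ be a non-trivial two-bridge knot, and let $M$ be the exterior of the union of $K$ and a meridian of $K$. Then $M$ contains an essential torus, and $\cS(M)$ is torsion free.
\end{corollary}

\begin{proof}
The link is the connected sum of $K$ and a Hopf link. It is non-split and has tunnel number one \cite{Mor}, so the theorem applies. Take a tubular neighborhood of $K$ which contains the meridian. Its boundary cuts $M$ into the exterior of $K$ and the product of a circle with a pair of pants. Both pieces have incompressible boundary, and neither is a thickened torus. Hence this torus is essential.
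\end{proof}

\subsection{Reduction to one family of relations}
Write $H=P\times[-1,1]$, where $P$ is a torus with one hole. Let $\iota$ be the elliptic involution of $P$, extended to $H$ by the identity on the second factor. It fixes every multicurve of $P$ up to isotopy, and so acts trivially on $\cS(H)$. Symmetries of this kind also underlie the mutation invariance of colored Jones polynomials \cite{MT}.

On $\partial H$ the map $\iota$ is the hyperelliptic involution. After an isotopy $\gamma$ is invariant, and since $\gamma$ separates, $\iota$ acts on it freely \cite{HS}. Choose $p\in\gamma$ and put $p'=\iota(p)$. The two halves of $\gamma$ are then $\alpha$ and $\iota(\alpha)$. After an equivariant isotopy we may assume that $\gamma$ is tangent to $\partial P\times\{0\}$ at $p$ and $p'$. The framing of $\gamma$ is invariant under $\iota$, so we can take it to point upward at both points.

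Let $c\subset P$ be one of the two boundary parallel arcs from $p$ to $p'$. The other is $\iota(c)$. Both can be kept in a thin collar of $\partial H$, and every link $s$ can be kept outside this collar. Define
\[E:\cS(H)\to\cS(H),\qquad E(s)=\cl_\alpha(s\sqcup c)-\cl_\alpha(s\sqcup\iota(c)).\]

\begin{lemma}\label{r.one}
The module $\cS(M)$ is the cokernel of $E$.
\end{lemma}

\begin{proof}
For $u\in\cS(H;\gamma)$ we have
\[\cl_{\iota(\alpha)}(u)=\iota\bigl(\cl_\alpha(\iota u)\bigr)=\cl_\alpha(\iota u).\]
By \eqref{eq.D}, the relations of $\cS(M)$ are the elements $\cl_\alpha(u-\iota u)$. It is enough to let $u$ run over simple diagrams on $P$, each consisting of an arc from $p$ to $p'$ and some non-trivial closed curves.

Suppose the arc is not boundary parallel. Then it is non-separating, its complement is an annulus, and the closed curves are parallel to the core of that annulus. Hence $u$ is the image of an $\iota$-invariant diagram under a diffeomorphism of $P$ fixing $\partial P$ pointwise. The mapping class group of $P$ relative to $\partial P$ is generated by the Dehn twists along two invariant curves, and these twists commute with $\iota$. It follows that $\iota u=u$, and the relation is zero.

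Otherwise $u=s\sqcup c$ or $u=s\sqcup\iota(c)$ for a multicurve $s$. Since $\iota(s)=s$, the relation is $\pm E(s)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.tunnel}}

\begin{proof}
By Lemmas \ref{r.odd} and \ref{r.one}, it is enough to show that $E\ot k$ is injective for every odd field $k$. We use the notation of Subsection \ref{sec.roots} and identify $\cS(H;k)$ with $\cS(P;k)$. By transparency (F2), the endomorphism $E\ot k$ is $Z$-linear.

Push $\gamma$ slightly into $H$, and let $[\gamma]\in\cS_{-1}(P;k)$ be its class. By (F1), the element $z=\Phi([\gamma]+2)\in Z$ is $\gamma$ threaded by $T_N$, plus $2$.

We claim that $z\ne0$. Since $\Phi$ is injective, we need $[\gamma]+2\ne0$. This element defines the function $2-\tr w$ on $SL_2(k)^2$, where $w\ne1$ is the word of $\gamma$. Suppose the function is zero. As $k$ is algebraically closed, it is also zero on $SL_2(k(t))^2$, where $t$ is an indeterminate. Then every value of $w$ is unipotent, and so has finite order. This is impossible, because $SL_2(k(t))$ contains a free group of rank two. The claim is proved.

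Let $s$ be a link in $H$. By transparency, we may compute the product $zs$ with the threaded curve $\gamma$ placed in a collar of $\partial H$ disjoint from $s$. In $M$ this curve bounds a disk which misses $s$ and gives its framing. Since
\[T_N(-A^2-A^{-2})=-A^{2N}-A^{-2N}=-2,\]
we get $zs=0$ in $\cS(M;k)$. Thus $z$ annihilates the cokernel of $E\ot k$.

Let $Q$ be the field of fractions of $Z$. As $z\ne0$, the map induced by $E$ on the finite dimensional vector space $\cS(P;k)\ot_ZQ$ is surjective, and hence injective. The $Z$-module $\cS(P;k)$ is torsion free, so it embeds into this vector space. Therefore $E\ot k$ is injective, and the theorem is proved.
\end{proof}

\begin{thebibliography}{BDIKP}
\bibitem[AF]{AF} N. Abdiel and C. Frohman, \emph{The localized skein algebra is Frobenius}, Algebr. Geom. Topol. 17 (2017).
\bibitem[BLP]{BLP} R. P. Bakshi, T. T. Q. L\^e and J. H. Przytycki, \emph{Kauffman bracket skein module of the connected sum of two solid tori}, arXiv:2604.09971.
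\bibitem[Ba]{Ba} J. W. Barrett, \emph{Skein spaces and spin structures}, Math. Proc. Cambridge Philos. Soc. 126 (1999).
\bibitem[BD]{BD} G. Belletti and R. Detcherry, \emph{On torsion in the Kauffman bracket skein module of 3-manifolds}, arXiv:2406.17454.
\bibitem[BW1]{BW1} F. Bonahon and H. Wong, \emph{Quantum traces for representations of surface groups in $SL_2(\BC)$}, Geom. Topol. 15 (2011).
\bibitem[BW2]{BW2} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra I: invariants and miraculous cancellations}, Invent. Math. 204 (2016).
\bibitem[BZ]{BZ} S. Boyer and X. Zhang, \emph{On Culler--Shalen seminorms and Dehn filling}, Ann. of Math. 148 (1998).
\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo and T. P\u{a}durariu, \emph{Cohomology of symmetric stacks}, preprint (2025).
\bibitem[Bu]{Bu} D. Bullock, \emph{Rings of $SL_2(\BC)$-characters and the Kauffman bracket skein module}, Comment. Math. Helv. 72 (1997).
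\bibitem[CCGLS]{CCGLS} D. Cooper, M. Culler, H. Gillet, D. D. Long and P. B. Shalen, \emph{Plane curves associated to character varieties of 3-manifolds}, Invent. Math. 118 (1994).
\bibitem[CS]{CS} M. Culler and P. B. Shalen, \emph{Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983).
\bibitem[DKS1]{DKS1} R. Detcherry, E. Kalfagianni and A. S. Sikora, \emph{Kauffman bracket skein modules of small 3-manifolds}, arXiv:2305.16188.
\bibitem[DKS2]{DKS2} R. Detcherry, E. Kalfagianni and A. S. Sikora, \emph{Skein modules and character varieties of Seifert manifolds}, preprint (2024).
\bibitem[GJS]{GJS} S. Gunningham, D. Jordan and P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem[GS]{GS} S. Gunningham and P. Safronov, \emph{Deformation quantization and perverse sheaves}, arXiv:2312.07595.
\bibitem[HS]{HS} A. Haas and P. Susskind, \emph{The geometry of the hyperelliptic involution in genus two}, Proc. Amer. Math. Soc. 105 (1989).
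\bibitem[HP]{HP} J. Hoste and J. H. Przytycki, \emph{The $(2,\infty)$-skein module of lens spaces; a generalization of the Jones polynomial}, J. Knot Theory Ramifications 2 (1993).
\bibitem[Ka]{Ka} E. Kalfagianni, \emph{Torsion in skein modules and shared knot surgeries}, arXiv:2608.12668.
\bibitem[Ki]{Ki} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.
\bibitem[Le1]{Le1} T. T. Q. L\^e, \emph{The colored Jones polynomial and the $A$-polynomial of knots}, Adv. Math. 207 (2006).
\bibitem[Le2]{Le2} T. T. Q. L\^e, \emph{On Kauffman bracket skein modules at roots of unity}, Algebr. Geom. Topol. 15 (2015).
\bibitem[LT]{LT} T. T. Q. L\^e and A. T. Tran, \emph{The Kauffman bracket skein module of two-bridge links}, Proc. Amer. Math. Soc. 142 (2014).
\bibitem[LY]{LY} T. T. Q. L\^e and T. Yu, \emph{Quantum traces and embeddings of stated skein algebras into quantum tori}, Selecta Math. 28 (2022).
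\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).
\bibitem[Mor]{Mor} K. Morimoto, \emph{On composite tunnel number one links}, Topology Appl. 59 (1994).
\bibitem[MT]{MT} H. R. Morton and P. Traczyk, \emph{The Jones polynomial of satellite links around mutants}, in Braids, Contemp. Math. 78 (1988).
\bibitem[Mot]{Mot} K. Motegi, \emph{Haken manifolds and representations of their fundamental groups in $SL(2,\BC)$}, Topology Appl. 29 (1988).
\bibitem[Pro]{Pro} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).
\bibitem[Prz]{Prz} J. H. Przytycki, \emph{Fundamentals of Kauffman bracket skein modules}, Kobe J. Math. 16 (1999).
\bibitem[PS1]{PS1} J. H. Przytycki and A. S. Sikora, \emph{On skein algebras and $Sl_2(\BC)$-character varieties}, Topology 39 (2000).
\bibitem[PS2]{PS2} J. H. Przytycki and A. S. Sikora, \emph{Skein algebras of surfaces}, Trans. Amer. Math. Soc. 371 (2019).
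\bibitem[St]{St} R. P. Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. 68 (1982).
\end{thebibliography}

\end{document}
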